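# Directed disjoint paths with congestion c: the threshold is at 2c pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a digraph and k terminal pairs, we ask for paths joining the pairs such that every vertex lies on at most c of them. For fixed k and c, we prove that this problem is polynomial-time solvable if k < 2c and NP-complete if k > 2c. Previously the only nontrivial polynomial case in general digraphs was (k,c) = (3,2), and hardness required k ≥ 3c−1. The boundary k = 2c remains open for c ≥ 2.

## 1. Introduction

In DDP(k,c) we are given a digraph and pairs (s₁,t₁),…,(s_k,t_k). We must find an s_i–t_i path for each i so that no vertex lies on more than c paths. The problem is trivial for k ≤ c.

**Previous results.** Fortune, Hopcroft and Wyllie [5] proved that DDP(2,1) is NP-complete. The effect of congestion was a long-standing question, on which an open problem of Lopes and Sau [11] also depended. Algorithms were found for acyclic digraphs [1], for bounded directed treewidth [9], and for highly connected digraphs [3,4]. Giannopoulou, Kawarabayashi, Kreutzer and Kwon [7] showed how to find paths of congestion 2 when disjoint paths exist. They conjectured that DDP(k,2) is polynomial for every k.

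Bentert, Cavallaro, Heindl, Kawarabayashi, Kreutzer and Schröder [2] refuted this conjecture and proved the best previous results:

- DDP(k,c) is NP-complete for k ≥ 3c−1.
- DDP(3,2) is polynomial-time solvable.

They asked whether 3c−1 is best possible. For c ≥ 3, every case with c < k < 3c−1 was open, even k = c+1.

**Theorem 1.** Let k,c ≥ 1 be fixed.

(a) If k < 2c, then DDP(k,c) is solvable in polynomial time.

(b) If k > 2c, then DDP(k,c) is NP-complete.

For c ≤ 2 this is contained in [2,5], so **we assume c ≥ 3 throughout**. We do not give an explicit bound on the exponent in (a).

The theorem also applies to the Disjoint Enough Directed Paths problem of [11], where some vertices may exceed the congestion bound c. If their number is fixed and k < 2c, that problem is polynomial: attach new terminals, guess the exceptional vertices, and bypass them. If k > 2c, it is NP-complete even with no exceptional vertices.

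**Method.** For (b), we send c+1 paths against c paths and amplify a one-unit imbalance into a unanimous choice by c paths.

For (a), we show that if all k paths pass substantially through one highly connected part of the digraph, then they can be permuted there arbitrarily. Every other such part then reduces to a two-commodity flow problem, which is easy for k < 2c. Hence at most one part of any decomposition is difficult, and a dynamic program can isolate it.

## 2. Hardness

We reduce from SAT to DDP(2c+1,c). Larger k follows by adding isolated pairs, and membership in NP is clear. The scheme of a chain of switches is from [5]. The idea of forcing a unanimous choice by counting paths on two routes is from [2].

There are c+1 *forward* pairs and c *backward* pairs. For vertex sets P and Q, the notation P → Q means all arcs from P to Q.

### 2.1 Construction

Put N = 4c. The **ladder** has vertices γ_n, δ_n for 1 ≤ n ≤ N+2 and α_n for 3 ≤ n ≤ N+2.

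Call n *narrow* if n > N, or if n is even and n ≤ 2c−6. For narrow n, identify δ_n with γ_n. Otherwise n is *wide*, and we add the arc γ_n → δ_n.

Define layers

X_n = {γ_n, δ_n, α_{n+2}} for 1 ≤ n ≤ N, and X_{N+1} = {γ_{N+1}, γ_{N+2}}.

The ladder has the following further arcs.

- X_{n−1} → X_n for 2 ≤ n ≤ N+1. For wide n we omit α_{n+1} → δ_n. If 2 is wide, we also omit γ₁ → δ₂.
- {α_n, δ_n} → {α_{n−1}, γ_{n−1}} for 4 ≤ n ≤ N+2.
- {α₃, δ₃} → {γ₁, γ₂}.

A **switch** consists of a ladder, vertices a, e, b, b′, b″, and vertices u_i, v_i, p_i, q_i, x_i, y_i for i ∈ {0,1}. Its additional arcs are:

- {δ₁, δ₂} → b and b′ → {α_{N+2}, γ_{N+2}};
- γ_{N+1+i} → u_i → v_i → p_i → x_i → a and v_i → q_i → e;
- y_i → p_{1−i} → b″ → q_i → {u_{1−i}, v_{1−i}} → b′;
- x_i → y_i, called *channel i*.

Take one switch for each occurrence of a literal and order the switches arbitrarily. From each switch, add arcs from a and e to the layer X₁ of the next switch. Add b⁺ → {y₀,y₁}, where b⁺ is the vertex b of the next switch. For the last switch, b⁺ is a new vertex.

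The **formula network** is a series of blocks, each consisting of parallel routes. Apart from channels, it uses new vertices, with a new vertex between any two consecutive channels.

- The block of a variable has one route for each truth value. This route passes in series through channel 0 of every switch whose literal that value makes false.
- The block of a clause has one route for each of its literals, through channel 1 of the corresponding switch.

All terminals are new vertices. The forward sources have arcs to X₁ of the first switch. In the last switch, a has arcs to c of the forward targets, and e has an arc to the start of the network. The end of the network is the remaining forward target. The backward sources have arcs to the last b⁺. The vertex b of the first switch has arcs to all backward targets.

### 2.2 A satisfying assignment gives a solution

We show that, for either i, all paths can cross a switch while avoiding channel 1−i.

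Start with (h₁,h₂) = (c−1,1) if i = 1, and with (c−2,2) if i = 0. For n ≤ N, set h_{n+2} = h_n + 1 − ε_n, where

- ε_n = 0 if n is narrow;
- ε_n = 2 if n ≥ 3 is wide and 1 ≤ h_n ≤ c−2;
- ε_n = 1 otherwise.

The c−3 narrow steps raise the even subsequence to c−2 or c−1. Wide steps with n ≥ 3 fix the values 0 and c−1 and decrease all values in between. Thus 0 ≤ h_n ≤ c−1 throughout, h_{N+1+i} = 0, and h_{N+2−i} = c−1.

Route h_n backward paths through γ_n and δ_n, and c−h_n through α_n. Route c−h_n forward paths through γ_n, h_n through α_n, and, for wide n, ε_n through δ_n. All loads are at most c, and each layer carries c+1 forward paths.

The omitted arcs are not needed. For n ≥ 3, the set X_{n−1}∖{α_{n+1}} carries at least two forward paths, which suffices to supply δ_n. If 2 is wide, then ε₁ = ε₂ = 1, so δ₁ supplies δ₂.

Now c forward paths continue along u_i v_i p_i x_i a. The other one continues along u_{1−i} v_{1−i} q_{1−i} e. The backward paths follow y_i p_{1−i} b″ q_i. Then c−1 of them reach b′ through u_{1−i}, and one through v_{1−i}. Channel 1−i is unused.

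Given a satisfying assignment, leave channel 0 unused for false literals and channel 1 unused for true literals. The last forward path can then cross the network. Sources of the same kind have identical neighbourhoods, so the paths can be given the correct sources.

### 2.3 A solution gives a satisfying assignment

Fix a solution. A switch is *in state i* if c forward paths contain u_i v_i p_i x_i a. In that case p_i, x_i and a are full, so:

(∗) A path entering this switch from the network uses channel 1−i and immediately returns to the network.

We show by induction that every switch is in some state. For the current switch, assume that:

- all earlier switches are in some state;
- every backward path contains b;
- every forward path reaches X₁ through earlier switches only.

These assumptions hold for the first switch.

**Backward paths in the ladder.** Before reaching b, a backward path can enter earlier switches only from the network. By (∗), it does not reach their vertices a or e. Hence it first enters the current ladder from b′ and stays there until it goes to b. In particular, b′ is full.

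Give α_n, γ_n, δ_n the level max(n,2). Every ladder arc that decreases the level decreases it by one. Such an arc starts at an α or δ and ends at an α or γ. Therefore, for n ≥ 3, a backward path avoiding α_n contains both γ_n and δ_n.

Inside the ladder, the only in-neighbour of δ₁ is γ₁. If 2 is wide, the only in-neighbours of δ₂ are γ₂ and δ₁. So each backward path contains both γ₁, δ₁ or both γ₂, δ₂.

Let H_n count the backward paths containing both γ_n and δ_n. We have shown that H₁+H₂ ≥ c, and that H_n is at least the number of forward paths through α_n.

**Forward paths in the ladder.** Since b is full, forward paths leave the ladder only from X_{N+1}. No ladder arc advances by more than one layer, so each forward path meets every layer. For n ≤ N this gives

- H_{n+2} ≥ c+1 − (c−H_n) = H_n+1 if n is narrow;
- H_{n+2} ≥ c+1 − 2(c−H_n) if n is wide.

In both cases H_n ≥ c−1 implies H_{n+2} ≥ c−1. Either H₁ ≥ c−1, or H₂ ≥ 2 and hence H_{2c−4} ≥ c−1. So one of γ_{N+1}, γ_{N+2} carries at most one forward path. For some i, exactly c forward paths therefore first leave the ladder to u_i, and one leaves to u_{1−i}.

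**The rest of the switch.** Each of the following steps is forced.

1. The c forward paths continue to v_i, because b′ is full.
2. Trace a backward path back from b′. It avoids u_i, v_i and the ladder, so it comes from q_i, and before that from b″.
3. The c forward paths continue to p_i and x_i, because b′, q_i and b″ are full.
4. A backward path reaches b″ from p_{1−i}. It cannot reach p_{1−i} from v_{1−i}, since that needs an earlier visit to q_i or to the ladder. So it comes from y_i and, as x_i is full, from b⁺.
5. The c forward paths go from x_i to a, because y_i is full.
6. The other forward path follows u_{1−i} v_{1−i} q_{1−i} e, because b′, p_{1−i}, u_i and v_i are full.

This completes the induction.

By (∗), the last forward path follows the routes of the network and uses at most one channel of each switch. Its routes in the variable blocks define an assignment. The literal it selects in each clause is true under this assignment. This proves Theorem 1(b). ∎

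## 3. Tools for the algorithm

From now on k < 2c. We work with slightly more general instances, in which every vertex has capacity c or 1. Vertices of capacity 1 are *thin*, and their number will be bounded.

The *load* of a family of walks at a vertex is its total number of visits. The family is *feasible* if no load exceeds the capacity. A *solution* is a feasible family of s_i–t_i walks, one for each pair. Such walks can always be shortened to paths.

The *pieces* of a family in a set U are its maximal subwalks inside U. If D is a strong component of G−X, we call X a *guard* of D.

### 3.1 Solid sets and rank

A set W is **solid** if, for every Z with |Z| < |W|/2, some strong component K_Z of G−Z contains all but at most |Z| vertices of W. This component is unique, and Z ⊆ Z′ implies K_{Z′} ⊆ K_Z.

Given a solid set W, the **rank** ρ(U) is the least size of a set Z with |Z| < |W|/2 and U ∩ K_Z = ∅. If no such Z exists, put ρ(U) = ⌈|W|/2⌉. Rank is monotone and subadditive, and a single vertex has rank at most 1. The rank of a walk is that of its vertex set.

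Parts (a) and (b) of the next lemma adapt arguments from [9].

**Lemma 2.** Let D have guard X.

(a) A feasible family of m walks has at most m + c|X| pieces in D.

(b) If X is not solid, there is a set Z with |Z| < |X|/2 such that every strong component of G[D]−Z has a guard smaller than X. If X is solid and |Z| < |X|/2, the same holds for every such component not contained in K_Z.

(c) Suppose U₁,…,U_r and U′₁,…,U′_r have rank at least |Z|+r with respect to a solid set. Then K_Z contains r disjoint paths, one starting in each U_i and one ending in each U′_j.

*Proof.* (a) Between two consecutive pieces, a walk visits X.

(b) A component of G[D]−Z lies in a strong component C of G−Z and has guard Z ∪ (X∩C). If X is not solid, some admissible Z satisfies |X∩C| < |X|−|Z| for all C. If X is solid and C ≠ K_Z, then |X∩C| ≤ |Z|.

(c) Add to G[K_Z] a source joined to each U_i and a sink joined from each U′_j. Deleting fewer than r vertices leaves a source and a sink. If Y is the set of deleted old vertices, both corresponding sets meet K_{Z∪Y}. Apply Menger's theorem. ∎

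### 3.2 A known routing theorem

A set W is *q-linked* in H if, for every U with |U| ≤ q, some strong component of H−U contains more than half of W. Call it the *big* component.

**Theorem 3 ([7,10]).** For each k there are q ≥ k and a polynomial-time algorithm for the following task. We are given H, a q-linked set, k distinct sources and k distinct targets. For every U with |U| < k, the big component of H−U is reachable in H−U from some source and reaches some target. The algorithm joins the sources to the targets, in the prescribed pairing, with congestion at most 2.

This combines two published results. The algorithmic Directed Grid Theorem [10] gives a large cylindrical wall lying on the same side as W of every separation of small order; see [8] for this formulation. Given the wall, [7, Theorem 9.1] finds either the paths or a separator of size less than k between the wall and the sources or targets; see also [3]. The hypothesis excludes such separators.

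### 3.3 Two commodities

**Lemma 4.** Consider a solvable instance with a bounded number of thin vertices, whose pairs are partitioned into two classes. In polynomial time we can find a feasible family joining the sources of each class bijectively to the targets of that class.

*Proof.* Let the classes have sizes k₁ and k₂. Since k₁+k₂ < 2c, there are integers d₁+d₂ = c with 2d_j ≥ k_j.

Fix a solution, and split each capacity as a₁\*(v)+a₂\*(v) so that class j fits within a_j\*. The algorithm maintains its own split a₁+a₂. On thin vertices it guesses the true split. On other vertices it starts with a_j(v) = d_j and keeps a_j(v) between d_j and a_j\*(v).

If each class has an integral single-commodity flow within its share, we are done. Otherwise some class j has a cut of capacity less than k_j. This cut contains a vertex v with a_j(v) < a_j\*(v). The vertex v is not thin, and the invariant gives a_j(v) ≥ d_j.

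Since 2d_j ≥ k_j, it is the only non-thin vertex in the cut with a_j(v) ≥ d_j. So we can identify v and move one unit of its capacity to class j. This preserves the invariant and happens at most c|V| times. ∎

## 4. The rerouting lemma

**Lemma 5.** For every p there are θ = θ(p), also depending on k and c, and a polynomial-time algorithm with the following behaviour. It receives an instance with at most p thin vertices, a solid set W, and a feasible family A₁,…,A_k,B₁,…,B_k. Each A_i starts at s_i, each B_i ends at t_i, and all 2k walks have rank at least θ. It outputs a solution.

### 4.1 Setup

The algorithm tries every sequence of at most θ operations of the following kinds, using sets Z, Z′ of size at most θ.

- Take a subwalk, or concatenate two walks already at hand.
- Take a root path in a fixed spanning out-tree or in-tree of a walk.
- Compute the paths of Lemma 2(c), where the given sets are walks at hand.
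- Apply Theorem 3 to K_Z minus the vertices common to two subfamilies of the walks at hand, with linked set W∩K_{Z′} and any terminals.

It then checks whether any k of its walks form a solution. For fixed θ this takes polynomial time.

Suppose it fails for every θ, and choose a failing input for each θ. All objects below are indexed by θ. We pass to subsequences finitely often, so that each integer we consider is constant or tends to infinity. All assertions are for sufficiently large θ. We obtain a contradiction by constructing a solution with boundedly many operations and bounded sets Z, Z′.

A set is **small** if its rank is bounded and **large** if its rank tends to infinity. A bounded union of small sets is small. Every small set avoids K_Z for some bounded Z.

A **ray** is a large path. A vertex is **early** on a ray if the initial segment ending there is small. To **truncate** a ray is to replace it by a large initial segment. This retains any given early vertex. For the B_i, all these notions are read backwards from t_i.

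### 4.2 Five facts about rays

**(F1)** *A large walk of load at most c contains a ray starting at its first vertex.*

Take a spanning out-tree of the walk, rooted at its first vertex. Its out-degrees are at most c. Form a path P from the root by always moving to a child whose subtree has greatest rank. In one step, the rank of the current subtree falls from r to at least (r−1)/c, and it ends at most 1.

For any fixed m, we can therefore choose m+1 nested subtrees rooted on P whose consecutive ranks differ by more than m. Their m differences are disjoint out-trees rooted on P, each of rank greater than m.

If P avoids K_Z and |Z| ≤ m, each difference contains an arc entering K_Z. Lemma 2(a) then gives m ≤ c|Z|+1. As m is arbitrary, P is large.

**(F2)** *For bounded Z, a ray can be truncated to a small head followed by a large tail inside K_Z. In particular, it can be truncated so that all its vertices in a given small set are early.*

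The ray has boundedly many pieces in K_Z, and its remaining vertices form a small set. Stop at the end of the first large piece.

**(F3)** *Boundedly many rays either have a common vertex that is early on all of them, or can be truncated to have no common vertex.*

For each common vertex, take the largest rank of the initial segments ending there. Let d be the least of these values. If d is bounded, the first outcome holds. Otherwise truncate each ray to its longest initial segment of rank less than d.

**(F4)** *Let 𝒮 be a bounded family of small paths and ℰ a bounded family of disjoint rays. Call S ∈ 𝒮 and E ∈ ℰ adjacent if S contains an early vertex of E. After truncating ℰ, there are a maximal matching and a common vertex for each matched pair, early on its ray, with this property: the part of each matched ray strictly after its chosen vertex avoids the part of every matched path up to its chosen vertex.*

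This is the familiar stable-matching proof of Pym's linkage theorem. By (F2), assume all intersections are early on the rays. Form a bipartite multigraph with one edge SE for each vertex of S∩E. Each S prefers earlier vertices, and each E prefers later ones, with ties broken arbitrarily.

A stable matching exists [6] and is maximal. A vertex violating the property cannot be a chosen vertex, since the rays are disjoint. It would therefore give a blocking edge.

To *splice* a matched pair, follow S to the chosen vertex and continue along E. The result is a ray.

**(F5)** *For a ray A, bounded Z and constant r, there are r disjoint rays in K_Z starting at early vertices of A.*

By (F2) and subadditivity, we can cut 3r disjoint rays T_j out of A inside K_Z. Take small initial segments of A and of each T_j, of rank at least |Z|+3r. Lemma 2(c) gives 3r disjoint paths in K_Z from early vertices of A, one ending early on each T_j.

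If r of them are large, we are done. Otherwise apply (F4) to 2r small ones and the T_j. There is a matching of size 2r, so every maximal matching has size at least r. Splice its pairs.

### 4.3 Separating the rays

By (F1), assume that all A_i and B_i are rays. Call A_i *private* if A_i∩A_j is small for every j ≠ i. Define this likewise among the B_i.

**(F6)** *Let ℰ consist of k² disjoint rays starting at early vertices of A_i. Suppose all their vertices have capacity c and lie on at most c−1 of the B_j. Then we can change the A_j, preserving feasibility, so that A_i becomes private and every other A_j becomes private or is merely truncated. Private rays remain private.*

By (F3), assume that every A_j and every E ∈ ℰ either are disjoint or share a vertex early on both. While some A_j meets between 1 and k−1 members of ℰ, discard those members. At most k(k−1) are discarded.

Let J index the A_j that meet a remaining member. Then i ∈ J, and each of these rays meets at least k members. For j ∈ J, choose a small initial segment S_j containing an early vertex of each member that A_j meets.

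Apply (F4). A maximal matching covers all S_j, and we replace each such A_j by its spliced ray. Beyond the splicing vertex, this ray avoids all other new rays A_l, so the total load there is at most c. No other load increases. Its intersections with the other A_l lie in the small set S_j. This proves (F6).

### 4.4 Proof of Lemma 5

We maintain a bounded set Z such that all vertices of K_Z have capacity c.

Suppose we find a small s_i–t_i walk that is feasible together with rays for the other pairs. Then we *finish* pair i: fix this walk, subtract its loads from the capacities, enlarge Z, and restart with one pair fewer. This happens at most k times, so assume it no longer happens.

**Step 1: for each set F of c indices, make ⋂_{i∈F} A_i small.**

We treat the sets F in turn. Truncation and (F6) preserve what has already been achieved.

By (F3), we may assume that the A_i with i ∈ F share an early vertex x. Enlarge Z so that K_Z avoids their initial segments up to x. By (F3), we may also assume A_j∩B_j = ∅ for every j, since a common early vertex would finish pair j.

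Choose i ∈ F. By (F5), take a family ℰ of k² disjoint rays in K_Z starting early on A_i.

Suppose some E ∈ ℰ and some B_l with l ∈ F share a vertex early on both. Let E₀ be the initial segment of E ending there. By (F2), truncate the 2k rays so that their vertices in E₀ are early.

Choose a shortest subpath J of E₀ from ⋃_{j∈F} A_j to ⋃_{l∈F} B_l. Say it goes from u ∈ A_j to v ∈ B_l. Its inner vertices meet only rays with indices outside F, and at most one ray per index. Their load is therefore at most

k−c < c.

Since u ∈ K_Z, it comes after x on A_j. Route pair l along A_l to x, along A_j to u, along J, and then along B_l. This walk is small. If j ≠ l, give pair j the walk that follows A_j to x and continues along A_l. It contains a ray by (F1).

Loads increase only at inner vertices of J, and only by one. This finishes pair l, contrary to our assumption.

By (F3), we can thus truncate so that ℰ avoids all B_l with l ∈ F. Each vertex of ℰ then lies on at most k−c < c of the B_l. By (F6), we can make A_i private. This completes Step 1.

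**Step 2: make all rays private.**

Enlarge Z so that every vertex of K_Z lies on at most c−1 of the A_i. Apply (F5) and (F6), with directions reversed, to make each B_i private. Enlarge Z so that the B_i are disjoint within K_Z. Now apply (F5) and (F6) to each A_i, and enlarge Z so that the A_i are also disjoint within K_Z.

**Step 3: join the pairs.**

By (F2), split each ray into a small head and a vertex-disjoint tail in K_Z. Let Y be the set of vertices lying both on the head of some A_i and on the head of some B_j. Put H = G[K_Z]−Y. By Step 2, all tails lie in H, and the heads have total load at most 1 on H.

Choose a bounded Z′ ⊇ Z with K_{Z′}∩Y = ∅. For bounded U, the set K_{Z′∪U} is strongly connected in H−U and contains all but boundedly many vertices of W. As |W| tends to infinity, W∩K_{Z′} is q-linked in H.

A set U of size less than k misses some A-tail and some B-tail, and both meet K_{Z′∪U}. So Theorem 3 joins the start of the tail of A_i to the end of the tail of B_i, for all i, with congestion 2 in H.

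Together with the heads, these paths join all pairs. The load on H is at most 3 ≤ c, and no load outside H has increased. This is the required contradiction. ∎

## 5. The algorithm

We prove the following statement, whose case p = 0 is Theorem 1(a).

**Theorem 6.** For fixed c ≥ 3, k < 2c and p, one can find in polynomial time a solution of every solvable instance with at most p thin vertices.

We use induction on k, simultaneously for all p. The case k = 0 is trivial. By attaching new terminals, assume that all terminals are distinct, sources have no in-arcs, and targets have no out-arcs.

### 5.1 Definitions

An **r-region** is a set with a guard of size at most r. The **trace** of a family on U is the multiset of pairs (first vertex, last vertex) of its pieces in U.

A **modification inside U** of a solution 𝒫 is a solution whose pieces in V∖U, with their entering and leaving arcs, form a submultiset of those of 𝒫. This relation is transitive and is preserved when U is enlarged. Such a modification has three useful properties.

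- On a set disjoint from U, it can only delete pieces.
- On a set containing U, it does not increase the number of pieces.
- It preserves each walk up to its first vertex in U and from its last vertex in U.

The **local instance** of 𝒫 on U consists of G[U] and a new thin vertex for each excursion between two consecutive pieces of a walk. This vertex has an arc from the end of the first piece and an arc to the start of the second. For each walk meeting U, its first and last vertices in U form a pair. Every solution of the local instance lifts to a modification inside U.

A solid set of G[U] remains solid in the local instance, and ranks do not decrease. Indeed, the new K_Z contains the old K_{Z∩U}.

Fix the following constants, with θ from Lemma 5:

- h = 4θ(p), w₁ = 8kh²+1, and r = 2w₁;
- p₁ = p+k+cr, θ₁ = θ(p₁), and w₂ = 4p₁θ₁+1;
- w = 2k(h+1)+2c(r+2w₂).

By Lemma 2(a), w bounds all numbers of pieces that occur in the correctness proof.

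### 5.2 Description

For each w-region D, and for D = V, we keep a list of traces with at most w pairs. With each trace we store a feasible family in G[D] realizing it. The lists contain the empty trace and are closed under taking submultisets. Apply the following rules until nothing changes.

**(R1)** Let L be the intersection of two w-regions. In all possible ways, add to G[L] at most w thin vertices of in-degree and out-degree one, and choose at most k pairs in L.

- With fewer than k pairs, run the algorithm given by induction.
- With k pairs, run Lemma 4 for every partition into two classes.

For each feasible family returned and each w-region D ⊆ L, list its trace on D if it has at most w pairs.

**(R2)** Let Y ⊆ D with |Y| ≤ w, and suppose all strong components of G[D]−Y are w-regions. List every trace of a feasible family of at most w walks in G[D] whose traces on these components are listed.

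Rule (R2) is implemented by the standard sweep of [5,9]. Guess all visits to Y, with their incident arcs and their order on the walks. This leaves boundedly many pairs in G[D]−Y.

Process the components in topological order. A state records the next vertex of each unfinished walk. At a component, the walks currently there choose last vertices forming a listed trace. Each then finishes or takes an arc to a later component. There are polynomially many states.

**Output.** If the list of V contains the required pairs, output the stored solution. Otherwise, consider each stored family for V, each way to join its walks by arcs into 2k walks, and each set W of size w₁. Run the algorithm of Lemma 5, and output any solution found.

The running time is polynomial, and every output is a solution. It remains to show that a solution is found whenever one exists.

### 5.3 At most one region is difficult

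A region is **settled** by a solution if the solution's trace on it is listed. It stays settled under modifications inside sets disjoint from it.

Let S be an r-region. Given a solid set of G[S], call a piece in S **heavy** if its rank in G[S] is at least 2θ₁. A heavy piece splits into two consecutive subwalks, each of rank at least θ₁.

A set L ⊆ S is a **core** for a solution if:

- L is the intersection of two (r+w₂)-regions; and
- for some solid set of G[S], every piece in S that meets L is heavy.

A solution **clears** L if it settles every (r+2w₂)-region contained in L. Applying (R1) to the local instance gives:

(†) If some walk misses the core L, then a modification inside L clears L.

**Lemma 7.** Let S be an r-region and 𝒞 a nonempty class of solutions. Suppose that for each 𝒫 ∈ 𝒞 and each core L ⊆ S for 𝒫, some modification of 𝒫 inside L∪(V∖S) belongs to 𝒞 and clears L. Then some member of 𝒞 settles S.

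*Proof.* Work with guards and ranks in G[S]. Let D have a guard of size at most w₂. We show, by induction on |D|, that every member of 𝒞 has a modification inside D∪(V∖S) that belongs to 𝒞 and settles D. Taking D = S proves the lemma.

By (R2), it suffices to choose Z with |Z| ≤ w₂ and settle the components of G[D]−Z one after another. Let X be a smallest guard of D.

If |X| < w₂, let Z be one vertex of D and use induction. If |X| = w₂ and X is not solid, take Z from Lemma 2(b). The components have smaller guards, so they are proper subsets of D, and induction applies.

Otherwise X is solid and has size w₂. There are at most p₁ pieces in S. Hence some Z with |Z| ≤ 2p₁θ₁ < w₂/2 makes K_Z avoid all pieces that are not heavy. Then L = D∩K_Z is a core. Clear it using the hypothesis. The remaining components have smaller guards by Lemma 2(b), so induction applies to them. ∎

**Lemma 8.** Let S and T be disjoint r-regions. Every solution has a modification inside S∪T that settles S or T.

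*Proof.* Call a modification inside S∪T *optimal* if it minimizes the number of pieces in S plus the number of pieces in T. Further modifications inside S, or inside T, preserve optimality. Assume that no optimal solution settles S.

Let 𝒫 be optimal. Apply Lemma 7 and (†) to the class of its modifications inside S. Since none settles S, one of them has a core in S met by all k walks. Thus:

(‡) Every optimal solution can be modified inside S so that each walk P_i has a heavy piece H_i in S, all with respect to one solid set.

We verify the hypothesis of Lemma 7 for T and the class of optimal solutions. Let L ⊆ T be a core for an optimal solution. Apply (‡); the set L remains a core. By (†), assume that all walks meet L. In particular, every walk has a heavy piece in T.

*No walk has two heavy pieces in T.* Suppose one does. In the local instance on T, keep the beginning of each walk through the first half of its first heavy piece. Also keep its end, starting with the second half of its last heavy piece. These 2k walks are feasible and have rank at least θ₁.

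They omit the thin vertex of at least one excursion. Delete that vertex and apply Lemma 5, noting that there are at most p₁ thin vertices. The lifted solution has fewer pieces in T and no more in S. This contradicts optimality.

Consequently all visits of P_i to L lie in one piece in T. They all precede H_i or all follow H_i. Partition the pairs into two classes accordingly.

Rule (R1) ran Lemma 4 on the local instance on L with this partition. Lift the returned family. It joins the sources bijectively to the targets, possibly in the wrong pairing.

Each new walk contains exactly one H_i. In the first class, this piece comes with the walk's final segment after L. In the second class, it comes with the initial segment before L.

Form the local instance of this family on S, but with the desired pairing: pair the first vertex in S of the walk from s_i with the last vertex in S of the walk to t_i. Splitting the H_i supplies the walks required by Lemma 5, so this instance has a solution.

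Lifting it gives a solution with the correct pairing. Altogether we have made a modification inside L∪S. It has no more pieces in S or T, so it is optimal. Its pieces in L are among those returned by Lemma 4, so it clears L.

Lemma 7 now gives an optimal solution settling T. ∎

### 5.4 Proof of Theorem 6

Suppose the instance is solvable, but the list of V does not contain the required pairs. We show that the final stage of the algorithm succeeds.

A **chain** consists of a solution and sets V = D₀ ⊇ D₁ ⊇ … ⊇ D_m. For each j < m, there must be a set Y_j with |Y_j| ≤ w₁ such that:

- all strong components of G[D_j]−Y_j are r-regions;
- D_{j+1} is one of these components, and all the others are settled.

The last set of a chain is never settled, since repeated use of (R2) would then settle V. Moreover, all k walks meet the last set. Otherwise (R1) would give a modification inside it that settles it.

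Let Y ⊆ D_m with |Y| ≤ w₁, and suppose the components of G[D_m]−Y are r-regions. By repeated use of Lemma 8, a modification inside D_m settles all but at most one of them. Exactly one remains unsettled, because otherwise (R2) settles D_m. Thus we can **extend the chain using Y**.

Extending the trivial chain using ∅ gives a chain ending in a w₁-region. Among all such chains, choose one whose last set D is smallest. Let X be a smallest guard of D.

No chain ends in a subset of D with a guard of size less than w₁. Otherwise, extending it using one vertex would give a smaller w₁-region. It follows that |X| = w₁ and, by Lemma 2(b), that X is solid. From now on, K_Z and rank refer to X.

**Building walks of high rank.** We use a standard consequence of Menger's theorem. For any U there is a minimum U–X separator Y closest to X. Adding to U any vertex that reaches X in G−Y increases the maximum number of disjoint U–X paths. The symmetric statement holds for X–U paths.

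Put C₀ = D and Z₁ = ∅. For j = 1,…,h+1, do the following.

1. Extend the chain using Z_j∩C_{j−1}. Call its new last set C_j.
2. Let u_{i,j} and v_{i,j} be the first and last vertices of walk i in C_j. Later extensions preserve the segments up to u_{i,j} and from v_{i,j}.
3. If j ≤ h, consider the 2k sets {u_{i,1},…,u_{i,j}} and {v_{i,1},…,v_{i,j}}. Form Z_{j+1} by adding to Z_j both closest minimum separators for each of these sets.

Throughout, |Z_j| ≤ 4kh² < w₁/2. Each C_j is a strong component of G[D]−Z_j and has no guard smaller than w₁. By Lemma 2(b), C_j ⊆ K_{Z_j}.

The component K_{Z_j} meets X and avoids the chosen separators. So each new vertex increases both numbers of disjoint paths. By induction, {u_{i,1},…,u_{i,j}} has j disjoint paths to X and j disjoint paths from X. In particular, its elements are distinct.

The set {u_{i,1},…,u_{i,h}} has rank at least h/4 = θ(p). Indeed, let |Z| < h/4. In each direction, at most 2|Z| of its h paths meet Z or have their X-end outside K_Z. So some u_{i,j} both reaches K_Z and is reached from it in G−Z, and therefore lies in K_Z. The same argument applies to the v_{i,j}.

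**The algorithm finds such walks.** Keep the part of walk i strictly before u_{i,h+1} and the part strictly after v_{i,h+1}. For j ≤ h, cut these parts at the arc first entering C_j and the arc last leaving C_j, respectively, where these arcs exist.

We obtain a feasible family of at most 2k(h+1) walks. It avoids C_{h+1}, and all u_{i,j}, v_{i,j} with j ≤ h occur among its ends.

Each settled component in the chain is contained in C_j or disjoint from it. So no cut falls inside a piece of a settled component, and the new family has listed traces on all of them. Its trace on C_{h+1} is empty. Applying (R2) outwards along the chain shows that its trace on V is listed.

The algorithm therefore stores a feasible family with the same ends. Joining this family along the cut arcs gives a walk from each s_i through u_{i,1},…,u_{i,h}, and a walk through v_{i,h},…,v_{i,1} to each t_i. All these walks have rank at least θ(p).

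The final stage tries this family with W = X, and Lemma 5 returns a solution. This proves Theorem 6 and completes the proof of Theorem 1. ∎

## 6. The remaining case

We have not settled k = 2c for c ≥ 2. This includes DDP(4,2), which was asked in [2]. Both proofs reach their limit there. The ladder needs c+1 paths in one direction to amplify an imbalance. In Step 1 of Lemma 5, the c pairs outside F could fill a vertex by themselves. For c = 1, the boundary case is NP-complete [5].
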